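# Finite-time blow-up at and below the threshold for the generalized Hartree equation, without symmetry or finite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhou classified the threshold solutions of the intercritical focusing generalized Hartree equation. For large gradient he assumed finite variance, or radial symmetry with restricted exponents. We remove these assumptions. Outside an explicit exceptional set, containing finitely many values of $p$ in each dimension, every such $H^1$ solution blows up in finite time in both directions or is the special solution $Q^+$. We also obtain finite-time blow-up below the threshold. The proof applies to the power nonlinear Schrödinger equation for all $0<s_c<1$. There, finite-time blow-up for general data was known only below the threshold and for $s_c\le 1/2$.

## 1. Introduction

On $\mathbb R^N$ consider
$$iu_t+\Delta u+F(u)=0,\qquad F(u)=\Phi|u|^{p-2}u,\qquad \Phi=|x|^{-\lambda}*|u|^p,\tag{1}$$
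where
$$\lambda=N-\gamma,\qquad 0<\gamma<N,\qquad p\ge2,\qquad s_c=\frac N2-\frac{\gamma+2}{2(p-1)}\in(0,1).$$
The equation is locally well posed in $H^1$ [AR1]. We write $(T_-,T_+)$ for the lifespan. Put
$$M=\|u\|_2^2,\qquad k=\|\nabla u\|_2^2,\qquad z=\Phi|u|^p,\qquad Z=\int z,\qquad E=\frac k2-\frac Z{2p},$$
$$\beta=N(p-2)+\lambda=2+2s_c(p-1),\qquad K=k-\frac{\beta}{2p}Z=\beta E-\frac{\beta-2}2k .$$
The mass $M$ and energy $E$ are conserved. The ground state $Q>0$ solves $-\Delta Q+Q=F(Q)$, satisfies $K(Q)=0$, and optimizes $Z\le CM^{p-\beta/2}k^{\beta/2}$. By scaling we may always arrange $M(u)=M(Q)$.

### Previous results

- Zhou [Z] classified solutions with $M=M(Q)$, $E=E(Q)$ and zero momentum, assuming that $Q$ is unique and nondegenerate. If $k>k(Q)$, he showed that the lifespan is finite or $u$ is a special solution $Q^+$, which converges to $e^{it}Q$ as $t\to\infty$. This case requires $|x|u_0\in L^2$, or else $u_0$ radial with $N\ge2$, $Np\le 3N+\gamma$ and $Np\le 2N-p+6$. See also [AR2] for the radial five-dimensional Hartree equation.
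- Fan, Li and Zhang [FLZ, Theorems 1.2 and 1.3] proved uniqueness and nondegeneracy of $Q$ for all our parameters; see also [XZZ]. So Zhou's assumptions on $Q$ hold.
- For general data with $M=M(Q)$, $E<E(Q)$ and $k>k(Q)$, Arora and Roudenko [AR1] proved that the solution blows up in finite time or is unbounded in infinite time.
- For the power NLS, this "blow-up or grow-up" alternative is proved in [HR, DWZ], and at the threshold in [GI]. Holmer and Roudenko conjectured that below the threshold the blow-up time is always finite. Yang [Y] proved this for the 3D cubic equation, and Liu and Yang [LY] for $N\ge2$ and $0<s_c\le1/2$. Their key estimate fails for $s_c>1/2$ [LY, Remark 3.3].

### New results

Call the parameters **exceptional** if
$$p=2+\frac2n\ \text{ for an integer }1\le n\le N-2,\qquad\text{or}\qquad(\gamma,p)=\Big(N-1,\,2+\frac2{N-1}\Big).$$
The Hartree case $p=2$ is never exceptional.

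**Theorem 1.** Let $u_0\in H^1$ satisfy $M(u_0)=M(Q)$, $E(u_0)=E(Q)$ and $k(u_0)>k(Q)$. If the parameters are not exceptional, then either $u$ blows up in finite time in both directions, or $u=Q^+$ up to phase, space-time translations and time reversal.

For exceptional parameters the same holds with "is unbounded in $H^1$" in place of "blows up in finite time".

**Theorem 2.** Suppose the parameters are not exceptional. If an $H^1$ solution satisfies $\sup_{0\le t<T_+}K(u(t))<0$, then $T_+<\infty$. In particular, $u$ blows up in finite time in both directions if $E<0$, or if $M=M(Q)$, $E<E(Q)$ and $k(u_0)>k(Q)$.

**Theorem 3.** Theorems 1 and 2 hold, with no exceptional parameters, for $iu_t+\Delta u+|u|^{2p-2}u=0$ whenever $p>1$ and $0<\frac N2-\frac1{p-1}<1$.

We do not prove finite-time blow-up for exceptional parameters, which include $(N,\gamma,p)=(3,2,3)$.

The main step is a time-integrated virial inequality, Proposition 5. In one range of parameters we prove it by adapting [Y, LY] (Section 3). The other range, which includes $s_c>1/2$, needs a different idea (Section 4). Where the time-integrated energy concentrates, we show that the stress tensor is nearly divergence free and of low rank at a suitable scale. A virial identity then holds in the transverse directions, and this is enough.

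### Quoted results

For a solution with $M=M(Q)$ and $E=E(Q)$, put $\delta(t)=k(u(t))-k(Q)$. The following results of [Z], valid by [FLZ], are used only for Theorem 1.

**(Z1)** [Z, Lemma 2.5, Proposition 2.6]. The sign of $\delta$ is constant. The $H^1$ distance from $u(t)$ to $\{e^{i\theta}Q(\cdot-x_0)\}$ tends to $0$ uniformly as $\delta(t)\to0$.

**(Z2)** [Z, Lemma 4.4, Proposition 7.9, §7.5]. If $T_+=\infty$, $\delta>0$ and $\int_t^\infty\delta\le Ce^{-ct}$, then $u=Q^+$ up to phase and space-time translations.

## 2. Preliminaries and the main inequality

Constants $C,c>0$ may depend on $N,\gamma,p$ and the mass $M>0$. We write $\mathcal M$ for the uncentred maximal operator, and
$$\Gamma(x,y)=\frac{|u(x)|^p|u(y)|^p}{|x-y|^\lambda},\qquad \omega=\frac{x-y}{|x-y|}.$$
The exponent $2Np/(N+\gamma)$ lies strictly between $2$ and the Sobolev exponent. The Hardy–Littlewood–Sobolev inequality and interpolation therefore give
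$$\int_\Omega z\le C_H\|u\|_{L^2(\Omega)}^c\qquad\text{if }k\le H.\tag{2}$$

For a vector field $X$ put $P_X=\operatorname{Im}\int\bar u\,X\cdot\nabla u$ and $[X]=(X(x)-X(y))\cdot\omega/|x-y|$. Thus $[X]$ is the mean of $DX\,\omega\cdot\omega$ over the segment from $y$ to $x$. Define
$$\mathcal V_X^0=2\int DX:\operatorname{Re}(\nabla\bar u\otimes\nabla u)-\frac{p-2}p\int z\operatorname{div}X-\frac\lambda p\iint[X]\,\Gamma,$$
$$\mathcal V_X=\mathcal V^0_X+\int\nabla\operatorname{div}X\cdot\operatorname{Re}(\bar u\nabla u).$$
For $X=x$ we have $\mathcal V_X=2K$. For smooth $a,X$, bounded with their derivatives, $H^1$ solutions satisfy the standard identities
$$\frac d{dt}\int a|u|^2=2P_{\nabla a},\qquad \frac d{dt}P_X=\mathcal V_X.\tag{3}$$

We distinguish two regimes.

- **Short range:** $\gamma(p-2)<2$. Put $d_*=2s_c$, so that $d_*<\lambda$. Call $d$ *admissible* if $d_*\le d<\lambda$.
- **Long range:** $\gamma(p-2)\ge2$. Put $d_*=N-\frac2{p-2}$, so that $d_*\ge\lambda$. Call $d$ *admissible* if $d_*\le d<N$ and $d>\lambda$.

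For nonexceptional parameters, $d_*$ is not an integer $\ge2$, and we do not have $d_*=\lambda=1$.

A pair $(x,y)$ is **$(\Lambda,d)$-light** if $\int_{B(x,s)}|u|^2\le\Lambda s^d$ for all $s>|x-y|$ (short range), or for all $s>0$ (long range).

**Lemma 4.** For admissible $d$ there are $\alpha>0$ and $\vartheta\in(0,1]$, with $\vartheta<1$ if $d>d_*$, such that
$$\iint_{(\Lambda,d)\text{-light}}\Gamma\le C\Lambda^\alpha(k+Z)^\vartheta .$$

*Proof.* We use Hedberg's argument [H]. Let $G=\mathcal M|\nabla u|$. For a.e. $x$ and every ball $B=B(x,s)$ we have $|u(x)|\le C_0sG(x)+|B|^{-1}\int_B|u|$. Hence
$$|u(x)|\le \frac2{|B|}\int_B|u|\qquad\text{for } s=\frac{|u(x)|}{2C_0G(x)}.\tag{4}$$

*Short range.* Since $|B|^{-1}\int_B|u|^p\le Cs^{-\gamma}\Phi(x)$, (4) gives $|u|^{2p+\gamma}\le CzG^\gamma$. This yields the Coulomb–Sobolev inequality (cf. [MMV])
$$\int|u|^{q_*}\le C(k+Z),\qquad q_*=\frac{4p+2\gamma}{2+\gamma}.$$
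By symmetry, after replacing $\Lambda$ by $2^d\Lambda$, it suffices to count light pairs with $|u(y)|\le|u(x)|$. Sum over the dyadic shells $s/2\le|x-y|<s$. Since $d<\lambda<N$, the contribution is at most
$$C\int|u|^{2p-2}\sum_s s^{-\lambda}\min\{|u|^2s^N,\Lambda s^d\}\,dx\le C\Lambda^{\frac\gamma{N-d}}\int|u|^q,\qquad q=2p-\frac{2\gamma}{N-d}.$$
Here $2<q\le q_*$, with $q=q_*$ only if $d=d_*$. Interpolate with the mass.

*Long range.* The light pairs form a set $\Omega\times\mathbb R^N$. By (4),
$$|u|^{2+4/(N-d)}\le C\Lambda^{2/(N-d)}G^2\qquad\text{on }\Omega.\tag{5}$$
Since $d>\lambda$, we also have $|x|^{-\lambda}*|u|^2\le C\Lambda^{\lambda/d}$ on $\Omega$. The Riesz kernel is positive definite, so ordering $|u(x)|$ and $|u(y)|$ as before gives
$$\Big(\iint_{\Omega\times\mathbb R^N}\Gamma\Big)^2\le Z\iint_{\Omega\times\Omega}\Gamma\le CZ\Lambda^{\lambda/d}\int_\Omega|u|^{2p-2}.$$
Finally $2<2p-2\le2+4/(N-d)$, with equality only if $d=d_*$. Interpolate (5) with the mass. ∎

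**Proposition 5.** Suppose the parameters are not exceptional. There are $b\in(2,\beta]$ and $\kappa\in[1,2)$, with $b\le N(p-2)$ in the long range case, such that for each $\varepsilon\in(0,1)$ there is $C_\varepsilon\ge1$ with the following property.

Let $u$ solve (1) on $J=[t_1,t_2]$, where $1\le|J|\le3$, and put
$$g=1+\|\nabla u(t_1)\|_2+\|\nabla u(t_2)\|_2,\qquad A=g^\kappa+\int_J(k+Z)\,dt.$$
Let $\chi:\mathbb R^N\to[0,1]$ be smooth, with derivatives of orders $1,2,3$ bounded by $1/(C_\varepsilon A)$. Then
$$\int_J\!\int\chi^2\Big(\frac b{2p}z-|\nabla u|^2\Big)\le\varepsilon A+C_\varepsilon\Big(g\sup_J\|\chi u\|_2+\int_J\min\Big\{g,\int\chi^2z\Big\}dt\Big).\tag{6}$$

It suffices to prove this with $C\varepsilon A$ in place of $\varepsilon A$.

## 3. Proof of Proposition 5 when $d_*\le1$

The next lemma is a variant of the construction in [Y, LY]. The concave majorant, the maximal function $\Theta$ and the logarithmic averaging are all used there.

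**Lemma 6.** Fix $\varepsilon,\eta_1>0$. Consider densities $\rho=f^2$ with $0\le f\in H^1(\mathbb R)$ and $\int\rho\le M$. There are a functional $\mathcal G$ and, for each $\rho$, a function $\phi\in H^3(\mathbb R)$ such that:

(a) $\mathcal G(\tilde\rho)\le\mathcal G(\rho)+\int\phi(\tilde\rho-\rho)$ for every such density $\tilde\rho$;

(b) $|\phi|+|\phi'|\le C_{\varepsilon,\eta_1}$, $\ -\varepsilon\le\phi''\le1$, and $\|f\phi'''\|_2\le C\varepsilon\|f'\|_2$;

(c) $\phi''=1$ on every interval $I$ with $\int_I\rho\ge4\eta_1|I|>0$.

*Proof.* Let $V''=\rho$ and put
$$\bar\rho(x,y)=2\,\frac{V(y)-V(x)-V'(x)(y-x)}{(y-x)^2}=2\int_0^1(1-s)\rho(x+s(y-x))\,ds.$$
Let $\Theta(x)=\sup_y\bar\rho(x,y)$. Then $\Theta\ge\rho$, and $\Theta\to0$ at infinity. We have $\partial_x\bar\rho=2(\bar\rho-\rho(x))/(y-x)$, and $\bar\rho$ is a value of $\rho$ between $x$ and $y$. So $|\partial_x\bar\rho|\le4\sqrt\Theta\,\mathcal Mf'$ for every $y$. Hence $\Theta$ is locally absolutely continuous, with $|\Theta'|\le4\sqrt\Theta\,\mathcal Mf'$.

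For $\eta>0$, let $w_\eta\ge0$ be the least concave majorant of $V-\eta x^2/2$ minus that function. Then $\{w_\eta>0\}=\{\Theta>\eta\}=:\Omega_\eta$ is bounded and open. On each component $(l,r)$ the majorant is affine, and $w_\eta=w_\eta'=0$ at $l$ and $r$. Therefore
$$w_\eta''=(\eta-\rho)1_{\Omega_\eta}\le\eta-\rho,\qquad \eta|\Omega_\eta|\le M.$$
Put $\phi_\eta=\frac12(x-l)(x-r)$ on each component and $\phi_\eta=0$ elsewhere. If $\tilde w_\eta$ corresponds to $\tilde\rho$, integration by parts on each component gives
$$\int\phi_\eta(\tilde\rho-\eta)\ge-\int\phi_\eta\tilde w_\eta''\ge-\int\tilde w_\eta,$$
with equality for $\tilde\rho=\rho$. Thus $\mathcal G_\eta=-\int w_\eta$ and $\phi_\eta$ satisfy (a).

The majorant is a supremum of chords. So $w_\eta(x)$ is a supremum of affine functions of $\eta$, and a maximizing one has slope $\phi_\eta(x)$. Hence $\partial_\eta w_\eta(x)=\phi_\eta(x)$ for a.e. $\eta$.

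Choose a smooth nondecreasing $h$ that vanishes near $0$, equals $1$ on $[\eta_1,\infty)$, and satisfies $\eta h'+\eta^2|h''|\le\varepsilon$. Put
$$\mathcal G=\int\mathcal G_\eta h'\,d\eta,\qquad \phi=\int\phi_\eta h'\,d\eta=-\int w_\eta h''\,d\eta.$$
Then (a) and the bounds on $\phi,\phi'$ hold, and
$$\phi''=h(\Theta)-(\Theta-\rho)h'(\Theta),\qquad \phi'''=h'(\Theta)\rho'-(\Theta-\rho)h''(\Theta)\Theta'.$$
In particular $f|\phi'''|\le6\varepsilon\mathcal Mf'$, and (b) follows. For $x\in I$ as in (c), we have $\bar\rho(x,x+2|I|)+\bar\rho(x,x-2|I|)\ge2\eta_1$. So $\Theta(x)\ge\eta_1$ and $\phi''(x)=1$. ∎

Take $\kappa=1$. Take $b=\beta$ in the short range case, and $b=N(p-2)>2$ in the long range case. Since the parameters are not exceptional, there is an admissible $d\le1$. By Lemma 4, choose $\Lambda$ so small that light pairs contribute at most $\varepsilon(1+k+Z)$ to $Z$.

Let $\rho_i(t)$ be the marginal of $|\chi u(t)|^2$ in the variable $x_i$. Then $\|(\sqrt{\rho_i})'\|_2\le\|\partial_i(\chi u)\|_2$. With $\eta_1=\eta_1(\varepsilon)$ chosen below, put $Y(t)=\sum_i\mathcal G(\rho_i(t))$. This is continuous by (a) and (b).

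Fix $t_0\in J$, let $\phi_i$ correspond to $\rho_i(t_0)$, and put $a=\chi^2\sum_i\phi_i(x_i)$ and $X=\nabla a$. By (a),
$$Y(t)-Y(t_0)\le\int a\big(|u(t)|^2-|u(t_0)|^2\big).\tag{7}$$
The identities (3) extend to this weight by mollifying $\phi_i$, because the marginals are bounded and $\phi_i'''\in L^2$. So the right side of (7) is $C^2$ in $t$. At $t_0$ its first derivative has size at most $C_\varepsilon\|\chi u\|_2\|\nabla u\|_2$, and its second derivative is $2\mathcal V_X$.

The smallness of the derivatives of $\chi$ gives
$$DX=\chi^2\operatorname{diag}(\phi_i'')+O(\varepsilon),\qquad \partial_i\operatorname{div}X=\chi^2\phi_i'''+O(\varepsilon).$$
By (b), $DX\ge-C\varepsilon$, and the two quadratic terms of $\mathcal V_X$ at $t_0$ total at most $2\int\chi^2|\nabla u|^2+C\varepsilon(1+k)$.

Suppose $(x,y)$ is not light and $\chi(x)\ge\varepsilon$. Then some ball $B(x,s)$ has mass greater than $\Lambda s^d$, and it contains $y$ in the short range case. Necessarily $s\le(M/\Lambda)^{1/d}$, so $|\chi-\chi(x)|\le\varepsilon/2$ on the ball. Since $d\le1$, for small $\eta_1$ we have
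$$\int_{x_i-s}^{x_i+s}\rho_i\ge\tfrac14\varepsilon^2\Lambda s^d\ge8\eta_1s .$$
By (c), $DX=\chi(x)^2\mathrm{Id}+O(\varepsilon)$ on the ball. Consequently
$$\mathcal V_X(u(t_0))\le v(t_0),\qquad v:=-2\int\chi^2\Big(\frac b{2p}z-|\nabla u|^2\Big)+C\varepsilon(1+k+Z).$$

Thus at every $t_0$, $Y$ is touched from above by a $C^2$ function whose second derivative there is at most $2v(t_0)$. Hence $Y$ minus a second primitive of $2v$ is concave. Using (7) at the endpoints,
$$-2\int_Jv\le Y'(t_1+)-Y'(t_2-)\le C_\varepsilon g\sup_J\|\chi u\|_2 .$$
This proves (6). ∎

## 4. Proof of Proposition 5 when $d_*>1$

Put $j=\lfloor d_*\rfloor$, so that $1\le j<d_*<j+1\le N$. In the short range case $j=1$, and we take
$$b=(N-1)(p-2)+\lambda-1=2+(2s_c-1)(p-1)>2 .$$
In the long range case we take $b=(N-j)(p-2)>2$.

Define
$$S=\int_J\operatorname{Re}(\nabla\bar u\otimes\nabla u)\,dt,\qquad \zeta=\int_Jz\,dt,\qquad \bar\Gamma=\int_J\Gamma\,dt,$$
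$$\mu=\operatorname{tr}S+\zeta,\qquad \nu=\sum_{i=1,2}\big(g|u(t_i)|^2+g^{-1}|\nabla u(t_i)|^2\big).$$
We identify densities with measures. Note that $\|\mu\|_1\le A$ and $\|\nu\|_1\le Cg$.

### 4.1. Local estimates

For a ball $B=B(x_0,r)$, let $\psi\ge0$ be a rescaled fixed bump function supported in $B$, with $\int\psi=1$ and $\psi\ge cr^{-N}$ on $\frac12B$. Put $u_B=\int\psi u$, $w=u-u_B$, and
$$\mathcal E_B(t)=r^{-1}\|w\|_{L^2(B)}\|\nabla u\|_{L^2(B)}+|B|^{-1}\int_B|u|\int_B|F(u)|.$$

**Lemma 7.**

(i) For every measurable $U\subset B$,
$$\int_J\mathcal E_B\le C\Big[(|U|/|B|)^c\mu(B)+\mu(B\setminus U)^c\mu(B)^{1-c}\Big].$$

(ii) If $X=rX_0((x-x_0)/r)$ with $X_0\in C_c^\infty(B(0,1))$, then
$$\Big|\int_J\mathcal V^0_X\,dt\Big|\le C_{X_0}\Big(r\nu(B)+\int_J\mathcal E_B\Big).$$

(iii) Let $0<d<N$, $\Lambda\ge1$ and $s_0\ge0$. If $\mu(B(x_0,s))\le\Lambda s^d$ for all $s>s_0$, then $\int_{B(x_0,s)}|u(t)|^2\le C_d\Lambda s^d$ for all $s>s_0$ and $t\in J$.

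*Proof.* (i) For $q<2$ close to $2$, the Sobolev–Poincaré inequality gives
$$r^{-1}\|w\|_{L^2(B)}\le C|B|^{1/2-1/q}\|\nabla u\|_{L^q(B)}.$$
Next, $|B|^{-1}\int_B\Phi\le C\inf_B\Phi$, because this holds for every translate of $|x|^{-\lambda}$. Since $|F|=\Phi^{1/p}z^{1-1/p}$, Hölder's inequality gives
$$|B|^{-1}\int_B|u|\int_B|F|\le C|B|^{1/p-1}\int_Bz^{1/p}\,\Big(\int_Bz\Big)^{1-1/p}.\tag{8}$$
Split $\|\nabla u\|_{L^q(B)}$ and $\int_Bz^{1/p}$ over $U$ and $B\setminus U$. Apply Hölder's inequality in $x$, and then in $t$.

(ii) Put $\xi=\int u\operatorname{div}X=\int w\operatorname{div}X$. Then $\operatorname{Im}\int\bar wX\cdot\nabla u=P_X+\operatorname{Im}(\bar u_B\xi)$. By (1) and (3), its time derivative is
$$\mathcal V^0_X+\int\nabla\operatorname{div}X\cdot\operatorname{Re}(\bar w\nabla u)+\operatorname{Re}\Big(\bar u_B\int F\operatorname{div}X\Big)+\operatorname{Im}(\overline{\dot u_B}\,\xi).$$
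We have $|\dot u_B|\le C|B|^{-1}\int_B(r^{-1}|\nabla u|+|F|)$ and $|\xi|\le C\min\{\int_B|w|,\int_B|u|\}$. So the last three terms are $O(\mathcal E_B)$. At $t_1$ and $t_2$,
$$\Big|\int\bar wX\cdot\nabla u\Big|\le Cr\|u\|_{L^2(B)}\|\nabla u\|_{L^2(B)}\le Cr\nu(B).$$

(iii) The function $v=\int\psi|w|^2=\int\psi|u|^2-|u_B|^2$ satisfies
$$\dot v=2\operatorname{Im}\int\bar w\,\nabla\psi\cdot\nabla u+2\operatorname{Im}\Big(\bar u_B\int\psi F\Big)=O(r^{-N}\mathcal E_B).$$
Poincaré's inequality gives $\int_Jv\le Cr^{2-N}\mu(B)$. By (i) and $|J|\ge1$, we get $\sup_Jv\le C\Lambda r^{d-N}$ for $s_0<r\le1$.

Also $|u_{B/2}-u_B|^2\le Cv$ and $|u_{B(x_0,1)}|\le C$. Summing a geometric series gives $|u_B|^2\le C\Lambda r^{d-N}$ for dyadic $r\in(s_0,1]$. Hence $\int_{B/2}|u|^2\le C\Lambda r^d$ for these $r$. This proves the claim for $s<1/4$. For $s\ge1/4$ use the total mass. ∎

### 4.2. Good scales

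Fix an admissible $d_1\in(d_*,j+1)$. By Lemma 4 and Young's inequality, there is $\sigma>0$ such that
$$\iint_{(\Lambda,d_1)\text{-light}}\Gamma\le\varepsilon(k+Z)+C_\varepsilon\Lambda^\sigma.\tag{9}$$
Choose $d\in(d_1,j+1)$ and $\kappa\in[1,2)$ with $d-\kappa(d-1)\le1/\sigma$. This is possible because the left side tends to $1-j\le0$ as $(d,\kappa)\to(j+1,2)$. Put $L=A/g$ and $\Lambda_0=g^{1/\sigma}$. Since $A\ge g^\kappa$,
$$AL^{-d}\le\Lambda_0.\tag{10}$$

For $n\in\mathbb Z$ let $r_n=2^{-n}$ and
$$D_n(x)=\sup_{s\ge r_n}s^{-d}\mu(B(x,s)),\qquad m_n(x)=r_n^dD_n(x),\qquad \Sigma_n(x)=\int_{|y-x|\le r_n}\omega\otimes\omega\,\bar\Gamma(x,y)\,dy.$$
Directly from the definition,
$$D_{n-1}\le D_n\le2^dD_{n-1},\qquad 0<D_n\le Ar_n^{-d},\qquad D_n(y)\le(1+|x-y|/r_n)^dD_n(x).\tag{11}$$
Call $(x,n)$ a *record* if $D_n(x)>D_{n-1}(x)$. At a record,
$$\mu(B(x,2r_n))\ge m_n(x),\qquad \mu(B(x,Rr_n))\le R^dm_n(x)\quad(R\ge1).\tag{12}$$
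The second inequality holds for every $(x,n)$.

By the one-third trick, fix finitely many dyadic grids such that every ball of radius $r_n/6$ lies in a cube of side $r_n$ from one of them. For each grid, let $Y_n$ equal $\mu(I)^{-1}\int_I(S,\zeta,\Sigma_n)$ on each cube $I$ of side $r_n$, and $0$ if $\mu(I)=0$. For an integer $h\ge5$, let $e_n$ be the sum of the four densities
$$e_n^1=r_n\nu\,1_{\{r_n\le L\}},\qquad e_n^2=\operatorname{tr}(\Sigma_{n-h}-\Sigma_{n+h}),$$
$$e^3_n=\mu\,1_{\{2^{-h}\le\mu/(r_n^{d-N}D_n)\le2^h\}},\qquad e^4_n=\mu\sum_{\text{grids}}|Y_{n+h}-Y_{n-h}|^2.$$
We claim that
$$\sum_n\|e_n\|_1\le C_hA.\tag{13}$$
For $e^1$ use $Lg=A$. The sum of the $e_n^2$ telescopes. For $e^3$, note that $r_n^{d-N}D_n$ grows at least by the factor $2^{N-d}>1$ at each step, so each point is counted $O(h)$ times.

For $e^4$, evaluate the matrix components of $Y_n$ as quadratic forms at a fixed unit vector. Since $\Sigma_n$ decreases in $n$, each resulting component $y_n$ is a $[0,1]$-valued supermartingale for $\mu$. Therefore
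$$\int(y_{n+1}-y_n)^2d\mu\le\int(y_{n+1}^2-y_n^2)\,d\mu+2\int(y_n-y_{n+1})\,d\mu .$$
The right side telescopes, and (13) follows.

Call a record $(x,n)$ **good** if $r_n\le L$ and $e_n(B(x,hr_n))\le m_n(x)/h$.

### 4.3. The virial inequality at a good scale

Put $\zeta_n=\operatorname{tr}\Sigma_n$ in the short range case, and $\zeta_n=\zeta$ in the long range case. The rank argument in the next proof is modelled on dimension estimates for divergence-free measures [A, ADHR].

**Lemma 8.** There is $h=h(\varepsilon)$ with the following property. If $(x,n)$ is good, and $0\le\varphi\le1$ is $4/r_n$-Lipschitz and vanishes outside $B(x,7r_n)$, then
$$\int\varphi\Big(\frac b{2p}\zeta_n-\operatorname{tr}S\Big)\le\varepsilon\,m_n(x).$$

*Proof.* Suppose there are counterexamples with $h\to\infty$; the solutions and intervals may vary. Push all measures forward by $y\mapsto(y-x)/r_n$ and divide them by $m_n(x)$. By (12), along a subsequence $\mu\rightharpoonup\mu_*$, where
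$$\mu_*(\bar B(0,2))\ge1,\qquad \mu_*(B(0,R))\le R^d\quad(R\ge1).\tag{14}$$

*The limits are constant multiples of $\mu_*$.* In one of the grids, $Y_{n-h}$ is constant on $B(0,h)$. We may assume that these constants converge to $(S_*,\zeta_*,\Sigma_*)$, where $S_*,\Sigma_*\ge0$ and $\operatorname{tr}\Sigma_*\le\zeta_*$. The cubes defining $Y_{n+h}$ now have side $2^{-h}$. So the smallness of $e^4$ gives
$$(S,\zeta,\Sigma_{n+h})\rightharpoonup(S_*,\zeta_*,\Sigma_*)\,\mu_*.$$
By the smallness of $e^2$, also $\Sigma_n\rightharpoonup\Sigma_*\mu_*$.

*The limiting stress is divergence free.* Fix $R\ge2$, $B=B(0,R)$ and $X\in C_c^\infty(B)$. We apply Lemma 7 on the corresponding original ball, with $U$ the subset where $\mu>2^hr_n^{d-N}D_n$. By (11), (12) and the smallness of $e^3$, in the rescaled units
$$|U|\le C_R2^{-h},\qquad \mu(B\setminus U)\le h^{-1}+C_R2^{-h}.$$
Since $e^1$ is also small, Lemma 7(i) and (ii) give
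$$\int\Big(2S:DX-\frac{p-2}p\zeta\operatorname{div}X\Big)-\frac\lambda p\iint[X]\bar\Gamma\longrightarrow0.$$
In the double integral one of the two points lies in $B$. Pairs at distance more than $2^h$ contribute $O(2^{-h})$, because $X$ is bounded. Pairs at distance in $(2^{-h},2^h]$ contribute $O(1/h)$, by $e^2$. The remaining pairs contribute $\int DX:\Sigma_{n+h}+O(2^{-h})$. Hence
$$\int T:DX\,d\mu_*=0\quad\text{for all }X\in C_c^\infty,\qquad T=2S_*-\frac{p-2}p\zeta_*\,\mathrm{Id}-\frac\lambda p\Sigma_* .$$

*The rank is at most $j$.* The last identity says that $\mu_*$ is invariant under translations in the range of the symmetric matrix $T$. So $\mu_*(B(0,R))\ge cR^{\operatorname{rank}T}$ for large $R$. By (14), $\operatorname{rank}T\le j$. Taking the trace of $T$ over an $(N-j)$-dimensional subspace $W\subset\ker T$, we get
$$2\operatorname{tr}S_*\ge\frac{(N-j)(p-2)}p\zeta_*+\frac\lambda p\operatorname{tr}_W\Sigma_*.\tag{15}$$
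In the long range case this gives $\operatorname{tr}S_*\ge\frac b{2p}\zeta_*$.

In the short range case let $v$ be a unit normal to $W$. The kernel
$$|x|^{-\lambda}\big(1-\lambda(x\cdot v)^2/|x|^2\big)=\partial_v\big((x\cdot v)|x|^{-\lambda}\big)$$
is positive definite. Indeed, $|x|^{-\lambda}$ is a positive mixture of Gaussians, and $\partial_v((x\cdot v)e^{-s|x|^2})=-(2s)^{-1}\partial_v^2e^{-s|x|^2}$. So for real $\theta\in C_c^\infty$,
$$\iint\theta(x)\theta(y)\big(1-\lambda(\omega\cdot v)^2\big)\bar\Gamma\ge0 .$$
Passing to the limit as above gives $\lambda\,\Sigma_*v\cdot v\le\operatorname{tr}\Sigma_*$, that is, $\lambda\operatorname{tr}_W\Sigma_*\ge(\lambda-1)\operatorname{tr}\Sigma_*$. Then (15) gives $\operatorname{tr}S_*\ge\frac b{2p}\operatorname{tr}\Sigma_*$.

Along a further subsequence the functions $\varphi$ converge uniformly. In both cases the rescaled integrals in the statement then have a nonpositive limit. This is a contradiction. ∎

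### 4.4. Summation

Fix $h$ from Lemma 8. If $|x-y|<hr_n$, then $\mu(B(y,hr_n))\le(2h)^dm_n(x)$. So Fubini's theorem and (13) give
$$\int\sum_n\frac{e_n(B(x,hr_n))}{m_n(x)}\,d\mu(x)\le C_hA.$$
Put $\Lambda=2^{d\ell}\Lambda_0$, with $\ell$ a large integer. If $\sup_nD_n(x)>\Lambda$, then by (11) there are at least $\ell$ records $(x,n)$ with $\Lambda_0<D_n(x)\le\Lambda$. By (10) and (11), they all have $r_n\le L$. If none is good, the sum above is at least $\ell/h$. For $\ell=\ell(\varepsilon)$ large, such points $x$ have $\mu$-measure at most $\varepsilon A$.

Hence finitely many balls $B(x,2r_n)$, coming from good records with $D_n(x)\le\Lambda$, cover $\{\sup_nD_n>\Lambda\}$ up to $\mu$-measure $2\varepsilon A$. By Vitali's lemma, select disjoint ones $B(x_i,2r_{n_i})$, listed by decreasing radius, whose triples cover their union.

Let $0\le\psi_i\le1$ be $1/r_{n_i}$-Lipschitz, equal to $1$ on $B(x_i,6r_{n_i})$ and to $0$ outside $B(x_i,7r_{n_i})$. Put
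$$\varphi_i=\max_{l\le i}\psi_l-\max_{l<i}\psi_l,\qquad \Psi=\sum_i\varphi_i=\max_i\psi_i,$$
with $\varphi_1=\psi_1$. Because the radii decrease, $\varphi_i$ is $2/r_{n_i}$-Lipschitz. Since $r_{n_i}\le A$, Lemma 8 applies to $\chi^2\varphi_i$. By (12) and disjointness, $\sum_im_{n_i}(x_i)\le A$. Therefore
$$\int\chi^2\Big(\frac b{2p}\zeta-\operatorname{tr}S\Big)\le\varepsilon A+\frac b{2p}\int\chi^2\Big[(1-\Psi)\zeta+\sum_i\varphi_i(\zeta-\zeta_{n_i})\Big].$$

Let $\mathcal R$ be the set of pairs $(x,y)$ such that $\mu(B(x,s))\le8^d\Lambda s^d$ for all $s>|x-y|$ (short range), or for all $s>0$ (long range). It contains every pair with $\sup_nD_n(x)\le\Lambda$. In the short range case it also contains every pair with $x\in B(x_i,7r_{n_i})$ and $|x-y|>r_{n_i}$. So the last integral is at most
$$2\varepsilon A+\iint_{\mathcal R}\chi(x)^2\,\bar\Gamma .$$
By Lemma 7(iii), and the mass bound for $s\ge1$, the pairs in $\mathcal R$ are $(C\Lambda,d_1)$-light at every $t\in J$. Since $\Lambda^\sigma\le C_\varepsilon g$, (9) gives
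$$\iint_{\mathcal R}\chi(x)^2\,\Gamma\le\min\Big\{\int\chi^2z,\ \varepsilon(k+Z)+C_\varepsilon g\Big\}.$$
Integrating over $J$ proves (6). ∎

## 5. Proof of Theorem 2

From now on constants may also depend on $E$, so $Z\le C(1+k)$. Call a solution **tame** if $T_+=\infty$. For exceptional parameters we require in addition that it be bounded in $H^1$ on $[0,\infty)$.

**Lemma 9.** A tame solution satisfies $\sup_{t\ge0}\int_t^{t+1}k<\infty$.

*Proof.* We may assume the parameters are not exceptional. We have $\frac b{2p}Z-k=\frac{b-2}2k-bE$. So (6), with $\chi=1$ and small $\varepsilon$, gives $\int_J(1+k)\le Cg^\kappa$.

For $t\ge1$ and $0\le s\le1$ put $y(s)=\int_{t-s}^{t+1+s}(1+k)$. Then $y'\ge cy^{2/\kappa}$ on $[0,1]$. Since $2/\kappa>1$, this forces $y(0)\le C$. ∎

Call $J=[t_1,t_2]$ an *$H$-interval* if $1\le|J|\le3$ and $k(t_1)$, $k(t_2)$ and $\int_Jk$ are at most $H$. For exceptional parameters we also require $\sup_Jk\le H$.

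For a tame solution and large $H$, Lemma 9 shows that $[0,\infty)$ can be divided into $H$-intervals. So can any subinterval of length at least $1$ with $k\le H$ at its endpoints.

Given small $\varepsilon'>0$, choose a smooth radial $0\le\chi\le1$ that vanishes on $B(0,1)$, equals $1$ outside a compact set, and satisfies $|x||\nabla\chi|\le\varepsilon'$. Put
$$\chi_R=\chi\Big(\frac{x-x_0}R\Big),\qquad X_R=(1-\chi_R^2)(x-x_0)=\nabla a_R,\qquad P_R=P_{X_R},$$
where $a_R(x_0)=0$. Then $DX_R=(1-\chi_R^2)\mathrm{Id}+O(\varepsilon')$, and $|D^2X_R|\le\varepsilon'$ for large $R$. Also
$$|X_R|\le\min\{|x-x_0|,C_{\varepsilon'}R\},\qquad 0\le a_R\le\min\{|x-x_0|^2,C_{\varepsilon'}R^2\}.$$

**Lemma 10.** There is $c_1\in(0,1]$ with the following property. Given $H$ and $\varepsilon$, there are $\varepsilon',\eta,R_0>0$ such that
$$P_R(t_2)-P_R(t_1)\le c_1\int_JK+\varepsilon$$
whenever $J$ is an $H$-interval, $K\le0$ on $J$, $R\ge R_0$, and
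$$\int_{|x-x_0|>R/2}|u(t)|^2\le\eta\qquad(t\in J).\tag{16}$$

*Proof.* Write $Z_R=\int_{|x-x_0|>R}z$. For large $R$,
$$\mathcal V_{X_R}\le2K-2\int\chi_R^2|\nabla u|^2+CZ_R+C\varepsilon'(1+k).$$
For exceptional parameters, this and (2) prove the lemma with $c_1=1$.

Otherwise put $\mathcal W=\mathcal V_{X_R}-2\int\chi_R^2(\frac b{2p}z-|\nabla u|^2)$. Then
$$\mathcal W\le2K+CZ_R+C\varepsilon'(1+k),\qquad \mathcal W\le2\Big(k-\frac b{2p}Z\Big)+C\varepsilon'(1+k).$$
In the long range case, the second bound follows from $[X_R]\ge-C\varepsilon'$ and $b\le N(p-2)$. In the short range case, use $b\le\beta$ and $[X_R]=1-\chi_R(x)^2+O(\varepsilon')$ for $|x-y|\le R$. Pairs with $|x-y|>R$ are $(MR^{-d_*},d_*)$-light, so by Lemma 4 they contribute at most $\varepsilon'(1+k)$ for large $R$.

Let $c_1=(b-2)/(\beta-2)$. There is $H_0=H_0(E)$ such that $2(k-\frac b{2p}Z)\le c_1K$ when $k\ge H_0$. When $k\le H_0$, use the first bound, (2) and $K\le0$. In both cases
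$$\mathcal W\le c_1K+C\varepsilon'(1+k)+C\eta^c.$$

Integrate over $J$ and apply (6) to $\chi_R$ with parameter $\varepsilon'$. This is allowed for large $R$, since $A,g\le C_H$. We have $\|\chi_Ru\|_2\le\sqrt\eta$. By (2), for every $H'$,
$$\int_J\min\Big\{g,\int\chi_R^2z\Big\}dt\le\frac{gH}{H'}+C_{H'}\eta^c .$$
Choose first $\varepsilon'$, then $H'$, and finally $\eta$ and $R_0$. ∎

**Proposition 11.** A tame solution satisfies $\limsup_{t\to\infty}K(u(t))\ge0$.

*Proof.* We follow [DWZ], with Lemmas 9 and 10 replacing a uniform $H^1$ bound. If the claim fails, then after a time translation $K\le-c_0<0$ on $[0,\infty)$. Divide $[0,\infty)$ into $H$-intervals, and apply Lemma 10 with $\varepsilon=c_0c_1/2$ and $x_0=0$.

By (3) and Lemma 9,
$$\int_{|x|>R/2}|u(t)|^2\le\int_{|x|>R/4}|u_0|^2+\frac{C(1+t)}R.$$
So for large $R$, (16) holds on $[0,T+3]$, where $T=c_2R$ and $c_2>0$ is fixed and small. Summing over the intervals, and using $|\dot P_R|\le C(1+k)$ on the last one, gives $P_R(t)\le P_R(0)-ct+C$ on $[0,T]$. Hence
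$$0\le\int a_R|u(T)|^2\le\int a_R|u_0|^2+2TP_R(0)-cT^2+CT.$$
By dominated convergence, $\int a_R|u_0|^2=o(R^2)$ and $P_R(0)=o(R)$. Letting $R\to\infty$ gives a contradiction. ∎

This proves the first assertion of Theorem 2. If $E<0$, then $K\le\beta E<0$.

Suppose $M=M(Q)$, $E<E(Q)$ and $k(u_0)>k(Q)$. Equality $k=k(Q)$ would imply $Z\le Z(Q)$ and so $E\ge E(Q)$. Hence $k>k(Q)$ at all times, and $K\le\beta(E-E(Q))<0$. Time reversal handles $T_-$. ∎

## 6. Proof of Theorem 1

By (Z1), $\delta>0$. We have $Z=Z(Q)+p\delta$ and $K=-\frac{\beta-2}2\delta$. By (Z2) and time reversal, it suffices to show that a tame solution satisfies $\int_t^\infty\delta\le Ce^{-ct}$. We need three estimates.

**Currents.** For $M(v)\le M(Q)$, optimality of $Q$ gives
$$\mathcal D(v):=k(v)-k(Q)\big(Z(v)/Z(Q)\big)^{2/\beta}\ge0 .$$
Since $K(Q)=0$, Taylor's formula gives $\mathcal D(u)\le C\delta^2$. As in Banica [B], the quadratic polynomial $s\mapsto\mathcal D(e^{isa}u)$ is nonnegative. Hence
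$$|P_{\nabla a}|\le C\delta\|\nabla a\|_\infty.\tag{17}$$

**Persistence.** While $\delta\le1$, $u$ is bounded in $H^1$ and Lipschitz in time with values in $H^{-1}$. By interpolation, $Z$ and hence $\delta$ are then uniformly Hölder continuous. So on any interval $J$ with $|J|\ge1$,
$$\min\{1,\sup_J\delta\}\le C\Big(\int_J\delta\Big)^c.\tag{18}$$

**Lemma 12.** There are $\delta_0,\eta_0\in(0,1)$ with the following property. Suppose $\delta\le\delta_0$, $R\ge1$ and $\int_{|x-x_0|>R/2}|u|^2\le\eta_0$. If $X=x-x_0$ on $B(x_0,R)$, $\|DX\|_{\rm op}\le2$ and $|D^2X|\le1$, then $\mathcal V_X\le K$.

*Proof.* Put $\xi=\int_{|x-x_0|>R}(|\nabla u|^2+|u|^2+z)$. Let $\theta$ be a cutoff equal to $1$ on $B(x_0,R/2)$ and supported in $B(x_0,R)$. By (2),
$$0\le\mathcal D(\theta u)\le\mathcal D(u)-\int_{|x-x_0|>R}|\nabla u|^2+C\eta_0^c .$$
So $\xi\le C(\delta_0^2+\eta_0^c)$.

Let $Y=X-(x-x_0)$. For $|s|\le1/6$, the map $\Xi_s=x+sY$ is a diffeomorphism; call its Jacobian $\mathcal J_s$. Define $u_s$ by $u_s\circ\Xi_s=u\mathcal J_s^{-1/2}$. Then $M(u_s)=M(u)$, and
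$$k(u_s)=\int\big|(D\Xi_s)^{-T}\big(\nabla u-\tfrac12u\nabla\log\mathcal J_s\big)\big|^2,$$
$$Z(u_s)=\iint\big(\mathcal J_s(x)\mathcal J_s(y)\big)^{1-p/2}\frac{|x-y|^\lambda}{|\Xi_s(x)-\Xi_s(y)|^\lambda}\,\Gamma .$$
Since $Y=0$ on $B(x_0,R)$, the first two $s$-derivatives of both expressions are $O(\xi)$. At $s=0$, the derivative of $k-Z/p$ is $-\mathcal V_Y$. Thus the nonnegative function $f(s)=\mathcal D(u_s)$ satisfies
$$f(0)\le C\delta^2,\qquad |f''|\le C\xi,\qquad f'(0)=-\mathcal V_Y+O(\delta\xi).$$
Evaluating at $s=\pm\delta(\xi+36\delta^2)^{-1/2}$ gives $|\mathcal V_Y|\le C\delta(\xi+\delta^2)^{1/2}$. For small $\delta_0,\eta_0$ this is at most $|K|$. Finally, $\mathcal V_X=2K+\mathcal V_Y$. ∎

We now use the self-consistent choice of radius from [DR, GI]. Let $u$ be tame, and fix a large $H\ge k(Q)+1$. By (18), there is $c_0>0$ such that $\sup_J\delta\ge\delta_0$ implies $\int_J|K|\ge c_0$.

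Apply Lemma 10 with $\varepsilon=c_0c_1/2$. We may take $\eta\le\eta_0$, with $\varepsilon'$ small and $R_0$ large enough that $X_R$ satisfies the hypotheses of Lemma 12. Then, for $R\ge R_0$, on every $H$-interval where (16) holds,
$$P_R(t_2)-P_R(t_1)\le\frac{c_1}2\int_JK.\tag{19}$$
This follows from Lemma 10 if $\sup_J\delta\ge\delta_0$, and from Lemma 12 otherwise.

By (Z1), there are $\delta_1\in(0,1)$ and $R_1$ such that whenever $\delta(\tau)\le\delta_1$, the mass of $u(\tau)$ outside some ball $B(x_0,R_1)$ is at most $\eta/2$. Let $\tau'\ge\tau+1$ and $\delta(\tau),\delta(\tau')\le\delta_1$. Put
$$I=\int_\tau^{\tau'}\delta,\qquad R=R_2(1+I),$$
with $R_2$ a large constant. By (3) and (17), the mass outside $B(x_0,R/2)$ is at most $\eta/2+CI/R\le\eta$ throughout $[\tau,\tau']$. Summing (19), and using (17) at the two endpoints, we obtain
$$I\le C_2(1+I)\big(\delta(\tau)+\delta(\tau')\big).$$
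Hence, whenever $\delta(\tau),\delta(\tau')\le\min\{\delta_1,1/(4C_2)\}$,
$$\int_\tau^{\tau'}\delta\le2C_2\big(\delta(\tau)+\delta(\tau')\big).\tag{20}$$

By Proposition 11, $\liminf_{t\to\infty}\delta=0$. So (20) shows that $\delta$ is integrable, and (18) then gives $\delta(t)\to0$. Letting $\tau'\to\infty$ in (20) gives $\int_\tau^\infty\delta\le2C_2\delta(\tau)$ for all large $\tau$. Gronwall's lemma yields $\int_t^\infty\delta\le Ce^{-ct}$. ∎

*Remark on (Z2).* For $2<p<3$, the iteration in Step 2 of the proof of [Z, Proposition 7.9] gains only a bounded amount of decay as written. In the notation of [Z], it goes through if $h$ is compared with $\mathcal V=\mathcal V_k^A$ instead of $h^A$. Indeed, $|\mathcal V|+|\nabla\mathcal V|\lesssim e^{-e_0t}Q$ and $|\nabla Q|\lesssim Q$. So for $f(v)=|v|^{p-2}v$ and $w=h-\mathcal V$, the function $f(Q+\mathcal V+w)-f(Q+\mathcal V)-f'(Q)w$ and its gradient are
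$$O\big((e^{-e_0t}Q^{p-2}+|w|^{p-2})(|w|+|\nabla w|)\big).$$
By [Z, Lemma 7.3], a decay rate $c>e_0$ for $w$ then improves to any rate below $\min\{c+e_0,(p-1)c,(k+1)e_0\}$, as required.

## 7. Proof of Theorem 3

Now $F(u)=|u|^{2p-2}u$. Put $z=|u|^{2p}$, $\beta=N(p-1)$ and $d_*=2s_c$. The formulas for $E$ and $K$, and estimate (2), are unchanged. The nonlinear part of $\mathcal V_X^0$ is $-\frac{p-1}p\int z\operatorname{div}X$.

We follow the long range case. The coefficient $p-2$ becomes $p-1$, the terms containing $[X]$ and $\Sigma_n$ are deleted, and $\iint_{\Omega\times\mathbb R^N}\Gamma$ is read as $\int_\Omega z$. The nonlinearity enters in only five other places.

1. Lemma 4 holds for every $d\in[d_*,N)$. It follows from (5) and interpolation, because $2<2p\le2+4/(N-d)$, with equality only if $d=d_*$.
2. Estimate (8) holds with $2p$ in place of $p$, by Hölder's inequality.
3. If $s_c\le1/2$, Section 3 applies with $d=d_*$ and $b=\beta$. If $s_c>1/2$, then $1<d_*<2$, and Section 4 applies with $j=1$ and $b=(N-1)(p-1)=2+(2s_c-1)(p-1)>2$. So no parameters are exceptional.
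4. In Lemma 12, $Z(u_s)=\int z\,\mathcal J_s^{1-p}$.
5. The statements (Z1) and (Z2) for this equation are proved in [DR, CFR].

The rest of Sections 5 and 6 is unchanged. ∎
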